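\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\def\w{\omega}\def\e{\varepsilon}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\N{\mathbb N}\def\T{\mathbb T}
\def\cH{\mathcal H}\def\cD{\mathcal D}\def\cO{\mathcal O}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\covol}{covol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Hausdorff measure in inhomogeneous approximation]
{Hausdorff Measure in Inhomogeneous Diophantine Approximation for Every
Rotation and Every Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real matrix, every monotone error function and every gauge we
determine the Hausdorff measure of the set of well approximable targets. The
criterion is an explicit series for the $s$-dimensional measures, including
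Lebesgue measure, and for circle rotations with any gauge. We deduce a
dimension formula and give an application to polygonal billiards.
\end{abstract}
\maketitle

\section{Introduction}

Schmeling and Troubetzkoy \cite[Theorem 3.2]{ST}, and independently Bugeaud
\cite{B}, proved that for every irrational $\w$ the set
$$\{x\in\R/\Z:\ \|p\w-x\|<\psi(p)\text{ for infinitely many }p\in\N\}$$
has Hausdorff dimension $1/\mu$ when $\psi(p)=p^{-\mu}$ and $\mu>1$. Fan and Wu
\cite{FW} found that for other monotone $\psi$ the dimension can depend on
$\w$. After work of Liao and Rams \cite{LR}, it was computed for all $\w$ and
all monotone $\psi$ by Kim, Rams and Wang \cite{KRW}. The Lebesgue measure was
determined by Kurzweil \cite{Ku} for badly approximable $\w$ and by Fuchs and
Kim \cite{FK} in general. For full Hausdorff measure there are sufficient
conditions, coming from mass transference \cite{BV} and from ubiquity \cite{K}.
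The recent survey \cite{HHL} records that no complete criterion is known.

Less is known when $\w$ is replaced by a real $m\times n$ matrix $A$. Put
$$W_A(\psi):=\{x\in\T^m:\ \|Aq-x\|<\psi(|q|)\text{ for infinitely many }
q\in\Z^n\setminus\{0\}\},$$
where $|\cdot|$ is the supremum norm and $\|\cdot\|$ gives the induced distance
on $\T^m=\R^m/\Z^m$. The closest work is that of Kim and Neckrasov \cite{KN},
who express their results through the homogeneous count
$$\nu(Q,r):=\#\{(q,z)\in\Z^n\times\Z^m:\ |q|\le Q,\ |Aq-z|\le r\}.$$
Under the regularity assumption $\limsup\psi(2^{k+1})/\psi(2^k)<1$ they
determine the Lebesgue measure of $W_A(\psi)$ for every $A$. Under the same
assumption they give one sufficient condition for $\cH^s(W_A(\psi))=0$ and
another for $\cH^s(W_A(\psi))=\infty$, and point out that the two are not
complementary. They obtain the dimension for powers $\psi$ and a class of
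matrices which includes the nonsingular ones. For $n=1$ see also Laurent
\cite{L}.

We solve the problem for all $A$, all monotone $\psi$ and all gauges $f$. In
Theorem~\ref{main} we show that $\cH^f(W_A(\psi))=0$ if the graph of $\psi$ can
be covered by rectangles $[0,Q_i]\times[0,r_i]$ with
$$\sum_i\frac{Q_i^{\,n}f(r_i)}{\nu(Q_i,r_i)}<\infty,$$
and that otherwise $W_A(\psi)$ has full $\cH^f$-measure in the closure of the
orbit. As in \cite{ST}, signs and residue classes of $q$ may be prescribed.

We then make the criterion explicit. In Theorem~\ref{series} we prove that
$\cH^s(W_A(\psi))$ is zero or full according as
\begin{equation}\label{eq:series}
\sum_{k=0}^\infty\left(1-\frac{\psi(2^{k+1})}{\psi(2^k)}\right)
\inf_{\psi(2^k)\le r\le1}\frac{2^{kn}r^s}{\nu(2^k,r)}
\end{equation}
converges or diverges. This closes the gap between the two conditions of
\cite{KN}. It also removes the regularity assumption from their Lebesgue
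measure law (Corollary~\ref{leb}). Corollary~\ref{dim} gives
$\dim_HW_A(\psi)$ for every $A$ and $\psi$. For circle rotations
Theorem~\ref{rot} gives a continued fraction series, valid for every gauge,
which for $f(r)=r$ is exactly the series of Fuchs and Kim.

The difficulty is that an efficient cover of $W_A(\psi)$ may use balls much
larger than $\psi(|q|)$, each serving many dyadic ranges of $|q|$. We use linear
programming duality to decide how much mass each range should carry. The dual
problem asks for a fractional cover of the graph of $\psi$, and the key step,
Lemma~\ref{round}, turns a fractional cover into a true one at a bounded loss.
Counting clusters by $\nu$, and sorting pairs $(Q,r)$ by the sublattice which
the counted points span, are ideas used in \cite{KN}. The passage from open sets
to their intersection, Lemma~\ref{inter}, is a variant of a theorem of He
\cite{H}, in the line of Falconer's sets with large intersections \cite{F}. We
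include a proof.

Section~\ref{s2} collects the facts on Hausdorff measures and lattices which we
need. The number theoretic results are stated and proved in Section~\ref{s3}.
Section~\ref{s4} applies them to the billiards studied in \cite{ST}.

\section{Preliminaries}\label{s2}

Throughout, $\psi:\N\to(0,1]$ is non-increasing and tends to $0$. Let $G$ be the
closure of $A\Z^n$ in $\T^m$. It is a closed subgroup containing $W_A(\psi)$.
Let $d$ be its dimension and $\lambda$ its Haar probability measure. If $d=0$
then $G$ is finite, so we assume $d\ge1$. The main case is $G=\T^m$.

Balls $B(x,r)$ are open balls of $G$. Small balls are isometric to balls of a
$d$-dimensional normed space, with $\lambda$ a multiple of Lebesgue measure. In
particular $\lambda(B(x,r))\asymp r^d$ for $r\le1$. The constants in $\ll$ and
$\asymp$ may depend on $A$, on the gauge, and on the set $S$ introduced in
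Section~\ref{s3}.

\subsection{Hausdorff measure}

\begin{definition}
A gauge is a continuous non-decreasing function $f:[0,\infty)\to[0,\infty)$,
vanishing exactly at $0$, such that $r^{-d}f(r)$ is non-increasing. We put
$$\cH^f(Y):=\lim_{\delta\to0}\inf\Big\{\sum_if(\diam Y_i):\
Y\subset\bigcup_iY_i,\ \diam Y_i\le\delta\Big\}.$$
A set $Y\subset G$ has full $\cH^f$-measure if
$\cH^f(Y\cap\Omega)=\cH^f(\Omega)$ for every open $\Omega\subset G$.
\end{definition}

For $f(r)=r^s$ we write $\cH^s$. A gauge satisfies $f(tr)\le t^df(r)$ for
$t\ge1$. The condition on $r^{-d}f(r)$ loses no generality. If it fails, put
$f_*(r):=\inf_{0<t\le1}t^{-d}f(tr)$. This function is zero or a gauge, and
subdividing the covering sets gives $\cH^{f_*}\le\cH^f\ll\cH^{f_*}$ on $G$.

Upper bounds will come from the Hausdorff--Cantelli lemma: if
$\sum f(\diam Y_i)<\infty$ then $\cH^f(\limsup Y_i)=0$. Lower bounds will come
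from the following notion.

\begin{definition}
An open set $U\subset G$ is $f$-large if there is $c>0$ with the following
property. For every ball $B$ there is a measure $\sigma$ carried by $U\cap B$,
absolutely continuous with respect to $\lambda$, such that
$\sigma(G)\ge c\lambda(B)$ and $\sigma(Y)\le f(\diam Y)$ for all Borel sets $Y$.
\end{definition}

\begin{lemma}\label{inter}
If $U_1,U_2,\dots$ are $f$-large, then $W:=\bigcap_jU_j$ has full
$\cH^f$-measure.
\end{lemma}

\begin{proof}
If $r^{-d}f(r)$ is bounded, then $\cH^f\asymp\lambda$ on $G$. Since
$\sigma\le\cH^f$, we get $\lambda(U_j\cap B)\ge c_j\lambda(B)$ for all balls
$B$, with $c_j>0$. By the density theorem $G\setminus U_j$ is null, and we are
done.

Now let $r^{-d}f(r)\to\infty$ as $r\to0$, and suppose that
$\cH^f(W\cap\Omega)<\infty$ for a nonempty open set $\Omega$. Then
$W\cap\Omega$ has a cover by small balls $B_i=B(x_i,r_i)$ with
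$$\sum f(2r_i)<\infty\qquad\text{and}\qquad\sum\lambda(B_i)<\lambda(\Omega).$$
Put $Z_0:=\Omega\setminus\bigcup B_i$. Let $Z$ be the set of points of $\Omega$
all of whose neighborhoods meet $Z_0$ in positive measure. Then $Z\subset Z_0$
and $\lambda(Z_0\setminus Z)=0$, and $Z$ is nonempty and closed in $\Omega$. As
$Z\cap W=\emptyset$, Baire's theorem gives an index $j$ and an open set
$D\subset\Omega$ with $D\cap Z\neq\emptyset$ and $D\cap Z\cap U_j=\emptyset$.
Thus $\lambda(D\cap Z_0)>0$, and the $B_i$ cover almost all of $D\cap U_j$.

The measure $\tau:=\sum f(2r_i)\delta_{x_i}$ is finite and singular, so
$\tau(B(x,\rho))=o(\rho^d)$ for almost every $x$. Moreover almost every $x$ lies
in only finitely many of the balls $B(x_i,2r_i)$ and satisfies
$\|x-x_i\|\ne r_i$ for all $i$. Choose $x\in D\cap Z_0$ with these properties.
For small $\rho$, every $B_i$ which meets $B(x,\rho)$ satisfies
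$2r_i\le\|x-x_i\|<\rho+r_i$, and hence $x_i\in B(x,2\rho)$. The measure $\sigma$
attached to $U_j$ and $B(x,\rho)$ is absolutely continuous, so
$$c\lambda(B(x,\rho))\le\sum_i\sigma(B_i)\le\tau(B(x,2\rho))=o(\rho^d).$$
This is a contradiction.
\end{proof}

\subsection{Orbit segments and lattices}

For $Q,r>0$ put
$$N(Q,r):=\frac{Q^n}{\nu(Q,r)},\qquad
\cO_Q:=\{Aq:\ q\in\Z^n,\ |q|\le Q\}\subset G.$$
The number $\nu(Q,r)$ counts the points of the lattice
$\Lambda:=\{(q,Aq-z):q\in\Z^n,\ z\in\Z^m\}$ in $[-Q,Q]^n\times[-r,r]^m$. Let
$V(Q,r)$ be the linear span of these points. It increases with $Q$ and with $r$.

Let $V$ be a subspace of dimension $\ell$ spanned by vectors of $\Lambda$, and
write a basis of $V\cap\Lambda$ as the columns of a matrix. For
$\max(0,\ell-n)\le e\le\min(\ell,m)$, let $\kappa_e(V)$ be the largest modulus
of an $\ell\times\ell$ minor which uses exactly $e$ of the last $m$ rows. We set
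$\kappa_0(\{0\}):=1$ and
$$P_V(Q,r):=\max_e\ \kappa_e(V)\,Q^{n-\ell+e}r^{-e}.$$
All the exponents $n-\ell+e$ are non-negative integers. The next two lemmas are
standard geometry of numbers; compare \cite{KN}.

\begin{lemma}\label{poly}
We have $N(Q,r)\ll P_V(Q,r)$, uniformly in $V$, $Q$ and $r$. If $V=V(Q,r)$ then
$N(Q,r)\asymp P_V(Q,r)$.
\end{lemma}

\begin{proof}
The case $V=\{0\}$ is clear. Otherwise rescale the coordinates so that
$[-Q,Q]^n\times[-r,r]^m$ becomes $C=[-1,1]^{n+m}$. Then $V\cap\Lambda$ becomes
a lattice $\Gamma$ in a subspace $V'$, and the Cauchy--Binet formula gives
$\covol\Gamma\asymp Q^{-n}P_V(Q,r)$. By averaging, some translate of
$\frac12C\cap V'$ contains $\gg1/\covol\Gamma$ points of $\Gamma$. Their
differences lie in $C$, so $\nu(Q,r)\gg1/\covol\Gamma$.

If $V=V(Q,r)$, then $C$ contains $\ell$ independent vectors of $\Gamma$, so the
Voronoi cells of $\Gamma$ in $V'$ have diameter $O(1)$. The cells of the
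$\nu(Q,r)$ points of $\Gamma\cap C$ thus lie in a ball of radius $O(1)$, and
$\nu(Q,r)\covol\Gamma\ll1$.
\end{proof}

\begin{lemma}\label{count}
\begin{enumerate}
\item[(a)] $N(Q',r')\ll N(Q,r)$ if $Q'\le Q$ and $r'\ge r$. Changing $Q$ and $r$
by bounded factors changes $N(Q,r)$ by a bounded factor.
\item[(b)] A set of diameter at most $r$ contains $Aq$ for at most
$O(Q^n/N(Q,r))$ integer vectors $q$ with $|q|\le Q$.
\end{enumerate}
If $Q\ge1$ and $r\le1$, then in addition:
\begin{enumerate}
\item[(c)] The least number of balls of radius $r$ covering $\cO_Q$ is
$\asymp N(Q,r)$. Hence $1\ll N(Q,r)\ll r^{-d}$ and
$\liminf_{Q\to\infty}N(Q,r)\gg r^{-d}$.
\item[(d)] With $\ell=\dim V(Q,r)$ we have $N(Q,r)\gg r^{n-\ell}$, and
$N(Q/t,r/t)\ll t^{\ell-n}N(Q,r)$ for $t\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{poly} with $V=V(Q,r)$. Taking differences
bounds the number in (b) by $\nu(2Q,r)\ll\nu(Q,r)$.

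Part (b) gives the lower bound in (c). For the upper bound take a maximal subset
$\{Aq_1,\dots,Aq_J\}$ of $\cO_Q$, $|q_i|\le Q$, with mutual distances at least
$r$. The sets $q_i+\{q:|q|\le Q,\ \|Aq\|\le r/3\}$ are disjoint, have
$\nu(Q,r/3)$ elements each, and lie in $[-2Q,2Q]^n$. Hence $J\ll N(Q,r)$. The
last claim of (c) holds because $A\Z^n$ is dense in $G$.

For (d) let $V=V(Q,r)$. The minors defining the $\kappa_e(V)$ are the
coordinates of a nonzero vector of the lattice $\bigwedge^\ell\Lambda$, so
$\max_e\kappa_e(V)\gg1$. Since $e\ge\ell-n$, we get $P_V(Q,r)\gg r^{n-\ell}$.
Finally, $P_V$ is homogeneous of degree $n-\ell$.
\end{proof}

\section{Number theoretic results}\label{s3}

\subsection{The zero--full law}

\begin{definition}
A box is a pair $(Q,r)\in\N\times(0,1]$. Its cost is $c(Q,r):=N(Q,r)f(r)$. It
covers the integer $p\ge1$ if $p\le Q$ and $\psi(p)\le r$. We call $\psi$
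$f$-summable if some countable family of boxes of finite total cost covers all
but finitely many $p$.
\end{definition}

Call $S\subset\Z^n$ a \emph{progression} if
$S=\{q\in\Z^n\cap\Sigma:q\equiv q_0\bmod M\}$, where $\Sigma$ is a closed
orthant, $q_0\in\Z^n$ and $M\in\N$. If $G$ is disconnected we require $M=1$.
Define $W_A(\psi,S)\subset W_A(\psi)$ by allowing only $q\in S$.

\begin{theorem}\label{main}
Let $f$ be a gauge. If $\psi$ is $f$-summable then $\cH^f(W_A(\psi))=0$.
Otherwise $W_A(\psi)$ has full $\cH^f$-measure in $G$.

More generally, if none of $\psi_1,\psi_2,\dots$ is $f$-summable, then
$\bigcap_i(y_i+W_A(\psi_i,S_i))$ has full $\cH^f$-measure for all $y_i\in G$ and
all progressions $S_i$.
\end{theorem}

The proof uses three lemmas. Let $\cD:=\{1,\frac12,\frac14,\dots\}$, and let
$\rho_k\in\cD$ be defined by $\rho_k/2<\psi(2^k)\le\rho_k$. A \emph{dyadic box}
is a box $(2^j,r)$ with $r\in\cD$. We say that it \emph{dominates} the index $k$
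if $k\le j$ and $\rho_k\le r$.

\begin{lemma}\label{round}
Let $I$ be a finite set of indices, and let $x_r\ge0$, $r\in\cD$, satisfy
\begin{equation}\label{eq:frac}
\sum_{r\in\cD,\ r\ge\rho_k}\frac{x_r}{c(2^k,r)}\ge1\qquad\text{for all }k\in I.
\end{equation}
Then $I$ is dominated by a finite family of dyadic boxes of total cost
$\ll\sum_rx_r$. The constant does not depend on $I$.
\end{lemma}

\begin{proof}
Define the \emph{type} of a box $(Q,r)$ to be the pair $(V,e)$, where
$V=V(Q,r)$ and $e$ is the least index attaining the maximum in $P_V(Q,r)$. If
one of $Q,r$ is fixed, the spaces $V(Q,r)$ form a chain. So at most
$L:=(m+n+1)(m+1)$ types occur for each fixed $Q$, and at most $L$ for each
fixed $r$.

For every $k\in I$ we can therefore choose a type $\tau(k)$ such that
$$R_k:=\{r\in\cD:\ r\ge\rho_k,\ (2^k,r)\text{ has type }\tau(k)\}$$
contributes at least $1/L$ to the sum \eqref{eq:frac}. For a type $\tau$ put
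$$I_\tau:=\{k\in I:\tau(k)=\tau\},\qquad R_\tau:=\bigcup_{k\in I_\tau}R_k,
\qquad X_\tau:=\sum_{r\in R_\tau}x_r.$$
Each $r$ lies in at most $L$ of the sets $R_\tau$, so
$\sum_\tau X_\tau\le L\sum_rx_r$. It suffices to dominate each nonempty $I_\tau$
at cost $\ll X_\tau$.

Fix $\tau=(V,e)$, and put $a:=n-\dim V+e$ and $b(r):=\kappa_e(V)r^{-e}f(r)>0$.
By Lemma~\ref{poly}, boxes of type $\tau$ satisfy $c(2^k,r)\asymp2^{ak}b(r)$.
Hence
\begin{equation}\label{eq:prod}
2^{ak}\ll\sum_{r\in R_k}\frac{x_r}{b(r)}\qquad(k\in I_\tau).
\end{equation}
Let $r_k$ be a point of $R_k$ at which $b$ is least.

Suppose first that $a\ge1$. We use the boxes $(2^k,r_k)$, $k\in I_\tau$. For
every $y>0$,
$$\sum_{k\in I_\tau,\ b(r_k)>y}2^{ak}\ \ll
\sum_{r\in R_\tau,\ b(r)>y}\frac{x_r}{b(r)}.$$
Indeed, if $k$ is the largest index on the left, then the left side is at most
$2\cdot2^{ak}$, and $b>y$ on all of $R_k$, so \eqref{eq:prod} applies.
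Integrating over $y>0$ gives $\sum_{k\in I_\tau}2^{ak}b(r_k)\ll X_\tau$, as
required.

Suppose now that $a=0$. Let $j:=\max I_\tau$, and let $i\in I_\tau$ be an index
for which $\min R_i$ is greatest. Then $r_i\ge\min R_k\ge\rho_k$ for all
$k\in I_\tau$, so the single box $(2^j,r_i)$ dominates $I_\tau$. Since $a=0$,
the index $e$ is the smallest one occurring in $P_V$. Thus $r^eP_V(2^j,r)$ is
non-increasing in $r$. At $r=\min R_j\le r_i$ it equals $\kappa_e(V)$. By
Lemma~\ref{poly} and \eqref{eq:prod},
$$c(2^j,r_i)\ll P_V(2^j,r_i)f(r_i)\le b(r_i)\ll\sum_{r\in R_i}x_r\le X_\tau.
\qedhere$$
\end{proof}

\begin{lemma}\label{weights}
Suppose that $\psi$ is not $f$-summable. For every $K$ there are weights
$w_k\ge0$, $k\ge K$, finitely many of them nonzero, such that $\sum w_k\gg1$
uniformly in $K$ and
\begin{equation}\label{eq:pack}
\sum_{k:\ \rho_k\le r}\frac{w_k}{N(2^k,r)}\le f(r)\qquad\text{for all }r\in\cD.
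\end{equation}
\end{lemma}

\begin{proof}
We have $r^{-d}f(r)\ge f(1)$ for $r\le1$. So by Lemma~\ref{count}(c) there is
$c_0>0$ with $\liminf_{Q\to\infty}c(Q,r)>c_0$ for all $r\in\cD$. Consequently
each index is dominated by only finitely many dyadic boxes of cost at most
$c_0$.

We claim that for some $K'\ge K$ the set $I:=\{K,\dots,K'\}$ cannot be dominated
at total cost at most $c_0$. Otherwise choose such a dominating family for each
$K'$. Pass to a subsequence along which every dyadic box is eventually always
used or eventually never used. The boxes of the first kind have total cost at
most $c_0$. By the finiteness just noted, they dominate every $k\ge K$.
Replacing each $(2^j,r)$ by $(2^{j+1},r)$, we cover all $p\ge2^K$ at finite
cost. This is a contradiction.

By the claim and Lemma~\ref{round}, every non-negative solution of
\eqref{eq:frac} has $\sum x_r\gg c_0$. Minimizing $\sum x_r$ subject to
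\eqref{eq:frac} is a finite linear program, since only $r\ge\rho_{K'}$ matter.
Its dual is to maximize $\sum_{k\in I}w_k$ over $w_k\ge0$ subject to
\eqref{eq:pack}. Both programs are feasible, so their optimal values are equal.
\end{proof}

Fix a progression $S$ and put $S_k:=\{q\in S:2^{k-2}<|q|\le2^{k-1}\}$. Then
$\#S_k\gg2^{kn}$ for all large $k$.

\begin{lemma}\label{frost}
Suppose that $\psi$ is not $f$-summable. For every large $K$ there is an
absolutely continuous measure $\sigma$, carried by
$\bigcup_{k\ge K}\bigcup_{q\in S_k}B(Aq,\psi(2^k))$, such that $\sigma(G)\gg1$
uniformly in $K$ and $\sigma(Y)\le f(\diam Y)$ for all Borel sets $Y$.
\end{lemma}

\begin{proof}
Let $\mu_k$ be the probability measure with density
$$\phi_k:=\frac1{\#S_k}\sum_{q\in S_k}
\frac{\mathbf 1_{B(Aq,\rho_k/2)}}{\lambda(B(0,\rho_k/2))}.$$
If $\diam Y\le r$ and $\rho_k\le r$, the centers of the balls which meet $Y$
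form a set of diameter at most $2r$. So Lemma~\ref{count}(a),(b) gives
\begin{equation}\label{eq:mu}
\mu_k(Y)\ll\frac1{N(2^k,r)}\qquad(\diam Y\le r,\ \rho_k\le r).
\end{equation}

Take the weights of Lemma~\ref{weights} and put
$g_k:=w_k\rho_k^d\phi_k/f(\rho_k)$. For $j\le k$ we apply \eqref{eq:mu} to each
ball in the definition of $\phi_j$ and obtain
$$\int g_j\,d\mu_k\ll\frac{w_j}{f(\rho_j)N(2^k,\rho_j)}.$$
By \eqref{eq:pack} with $r=\rho_j$,
$$\sum_kw_k\int\sum_{j\le k}g_j\,d\mu_k\ll
\sum_j\frac{w_j}{f(\rho_j)}\sum_{k\ge j}\frac{w_k}{N(2^k,\rho_j)}\le\sum_jw_j.$$
Let $E_k:=\{x:\sum_{j\le k}g_j(x)\le C\}$ and $\sigma:=\sum_kw_k\,\mu_k|_{E_k}$.
For a large constant $C$, independent of $K$, Markov's inequality gives
$\sigma(G)\ge\frac12\sum w_k\gg1$. Considering the largest $k$ with $w_k>0$ and
$x\in E_k$, we also see that
\begin{equation}\label{eq:stop}
\sum_k\mathbf 1_{E_k}(x)g_k(x)\le C\qquad\text{for all }x.
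\end{equation}

Let $\diam Y>0$, and let $r$ be the least element of $\cD$ with $r\ge\diam Y$.
By \eqref{eq:mu} and \eqref{eq:pack}, the indices with $\rho_k\le r$ contribute
$O(f(r))$ to $\sigma(Y)$. The other indices satisfy
$\rho_k^{-d}f(\rho_k)\le r^{-d}f(r)$. By \eqref{eq:stop} their part of $\sigma$
has density at most $Cr^{-d}f(r)$. Since $\lambda(Y)\ll r^d$, they too
contribute $O(f(r))$. Thus $\sigma(Y)\ll f(\diam Y)$, and it remains to divide
$\sigma$ by a constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that the boxes $(Q_i,r_i)$ have finite total cost and cover all large
integers. Each box covers finitely many integers, so a point of $W_A(\psi)$ lies
in the $r_i$-neighborhood of $\cO_{Q_i}$ for infinitely many $i$. By
Lemma~\ref{count}(c) this neighborhood is covered by $O(N(Q_i,r_i))$ balls of
radius $2r_i$. The Hausdorff--Cantelli lemma gives $\cH^f(W_A(\psi))=0$.

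Suppose that $\psi$ is not $f$-summable. We have $W_A(\psi,S)=\bigcap_TU_T$,
where
$$U_T:=\bigcup_{q\in S,\ |q|\ge T}B(Aq,\psi(|q|)),\qquad T\in\N.$$
Translates of $f$-large sets are $f$-large. So by Lemma~\ref{inter} all
remaining claims follow once we show that $U_T$ is $f$-large.

The closure of $A(M\Z^n\cap\Sigma)$ is a closed subsemigroup of a compact group,
and hence a group. It contains $A(M\Z^n)$, so it equals $MG=G$. Let $B$ be a
ball of radius $R\le1$. By this density there are $O(R^{-d})$ vectors
$u_i\in M\Z^n\cap\Sigma$ such that the translates $B-Au_i$ cover $G$. Take $K$
large, with $2^{K-2}\ge T$ and $2^{K-1}\ge\max|u_i|$, and let $\sigma$ be given
by Lemma~\ref{frost}. For some $i$ we have $\sigma(B-Au_i)\gg R^d$. Restrict
$\sigma$ to $B-Au_i$ and translate it by $Au_i$. If $k\ge K$ and $q\in S_k$,
then $q+u_i\in S$ and $T\le|q+u_i|\le2^k$, so $\psi(2^k)\le\psi(|q+u_i|)$. The
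new measure is therefore carried by $U_T\cap B$, and it has the required
properties.
\end{proof}

\subsection{Series criteria and dimension}

\begin{theorem}\label{series}
Let $0<s\le d$. Then $\psi$ is $r^s$-summable if and only if the series
\eqref{eq:series} converges. Thus $\cH^s(W_A(\psi))=0$ if this series converges,
and $W_A(\psi)$ has full $\cH^s$-measure in $G$ if it diverges.
\end{theorem}

\begin{proof}
Write $\psi_k:=\psi(2^k)$, $\delta_k:=1-\psi_{k+1}/\psi_k$ and
$$h(Q,\rho):=\inf_{\rho\le r\le1}N(Q,r)r^s.$$
The series is $\sum\delta_kh(2^k,\psi_k)$.

Suppose that it converges. For each value $\rho$ of the sequence $(\rho_k)$, let
$k(\rho)$ be the last index at which it is taken, and put
$J(\rho):=\{k\ge k(\rho):\psi_k>\rho/4\}$. For $k\in J(\rho)$ we have
$\rho/4<\psi_k\le\rho$, so each $k$ lies in at most two of these sets. Replacing
$r$ by $\max(r,\rho)$ and using Lemma~\ref{count}(a), we get
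$$h(2^{k(\rho)+1},\rho)\ll h(2^k,\psi_k)\qquad(k\in J(\rho)).$$
Since $\psi_{k(\rho)}>\rho/2$, we also have
$$\sum_{k\in J(\rho)}\delta_k\ge
\frac1\rho\sum_{k\in J(\rho)}(\psi_k-\psi_{k+1})\ge\frac14.$$
Hence $\sum_\rho h(2^{k(\rho)+1},\rho)<\infty$. For each $\rho$ choose a box
$(2^{k(\rho)+1},r)$ with $r\ge\rho$ and cost at most $2h(2^{k(\rho)+1},\rho)$.
These boxes cover all integers at finite cost.

Conversely, take a family of boxes of finite total cost which covers all large
integers. By Lemma~\ref{count}(d), a box with $\dim V(Q,r)\ge n+s$ has cost
$\gg1$. We discard the finitely many such boxes. Each remaining box satisfies
$$\dim V(Q,r)-n-s\le-\e,\qquad\text{where }\e:=s+1-\lceil s\rceil\in(0,1].$$
Suppose that $(Q,r)$ covers $2^k$, and put $t:=\min(Q/2^k,r/\psi_k)\ge1$. By
Lemma~\ref{count}(a),(d),
\begin{align*}
h(2^k,\psi_k)&\ll N(Q/t,r/t)(r/t)^s\ll t^{-\e}c(Q,r)\\
&\le\big((2^k/Q)^\e+(\psi_k/r)^\e\big)\,c(Q,r).
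\end{align*}
Now $\sum_{2^k\le Q}(2^k/Q)^\e\ll1$, and
$$\sum_{\psi_k\le r}\delta_k\psi_k^\e=
\sum_{\psi_k\le r}(\psi_k-\psi_{k+1})\psi_k^{\e-1}
\le\int_0^ry^{\e-1}\,dy=\frac{r^\e}\e.$$
So the indices $k$ for which $(Q,r)$ covers $2^k$ contribute $O(c(Q,r))$ to the
series. Summing over the boxes shows that it converges.
\end{proof}

\begin{corollary}\label{leb}
For every $A$, the Lebesgue measure of $W_A(\psi)$ in $\T^m$ is $0$ or $1$
according as
$$\sum_{k=0}^\infty
\frac{2^{kn}\big(\psi(2^k)^m-\psi(2^{k+1})^m\big)}{\nu(2^k,\psi(2^k))}$$
converges or diverges.
\end{corollary}

Under the regularity assumption of \cite{KN} the difference in the numerator is
comparable to $\psi(2^k)^m$, and we recover \cite[Theorem 1.1]{KN}.

\begin{proof}
The $k$th term is comparable to $\delta_kN(2^k,\psi_k)\psi_k^m$. Since
$r^mP_V(Q,r)$ is non-decreasing in $r$, Lemma~\ref{poly} gives
$N(Q,\rho)\rho^m\ll N(Q,r)r^m$ for $\rho\le r$. So for $d=m$ the claim is
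Theorem~\ref{series} with $s=m$. For $d<m$ the set $W_A(\psi)$ is null. In this
case the bound $N(Q,r)\ll r^{-d}$, which also holds for $d=0$, shows that the
$k$th term is $\ll\psi_k-\psi_{k+1}$, so the series converges.
\end{proof}

\begin{corollary}\label{dim}
We have
$$\dim_HW_A(\psi)=\lim_{R\to0}\ \limsup_{Q\to\infty}\
\inf_{\psi(Q)\le r\le R}\frac{\log N(Q,r)}{\log(1/r)}.$$
\end{corollary}

\begin{proof}
The $\limsup$ is non-decreasing as $R$ decreases, so the limit $\Delta$ exists.
By Lemma~\ref{count}(c), $0\le\Delta\le d$.

Let $0<s<\Delta$. There are $R<1$ and infinitely many $Q$ with $N(Q,r)r^s\ge1$
for all $r\in[\psi(Q),R]$. For $r\in[R,1]$ we have $N(Q,r)r^s\gg R^s$. By
Lemma~\ref{count}(a), every box covering such a $Q$ has cost $\gg R^s$.
Infinitely many such boxes are needed, so $\psi$ is not $r^s$-summable and
$\dim_HW_A(\psi)\ge s$.

Let $\Delta<s<s'<d$. By Lemma~\ref{count}(c) we can fix $R<1/2$ so small that
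for each $r\in\cD$ with $r\le2R$ only finitely many $Q$ satisfy
$N(Q,r)\le2^sr^{-s}$. Let $Q_r$ be the largest of them, if there is one. Every
large $Q$ has some $r'\in[\psi(Q),R]$ with $N(Q,r')\le(r')^{-s}$. Rounding $r'$
up to $r\in\cD$, we see that $(Q_r,r)$ covers $Q$. For the gauge $r^{s'}$ these
boxes have total cost at most $2^s\sum_{r\in\cD}r^{s'-s}<\infty$. Hence
$\dim_HW_A(\psi)\le s'$.
\end{proof}

\subsection{Rotations of the circle}

Let $m=n=1$ and let $A=\w$ be irrational, so that $G=\T$. Let $q_1<q_2<\cdots$
be the denominators of the convergents of $\w$, and put $\eta_k:=\|q_k\w\|$. We
use the standard facts that $\frac12<q_{k+1}\eta_k<1$, that $q_{k+2}\ge2q_k$,
and that $\|p\w\|\ge\eta_k$ for $0<p<q_{k+1}$. For a gauge $f$ put
$$\beta_k:=\min_{q_k\le M\le q_{k+1}}\Bigg[
q_k\,f\Big(\frac{(M-q_k)\eta_k}{q_k}\Big)+\sum_{M\le p<q_{k+1}}f(\psi(p))
\Bigg],$$
where $M$ runs over integers.

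\begin{theorem}\label{rot}
If $\sum\beta_k<\infty$ then $\cH^f(W_\w(\psi))=0$. If $\sum\beta_k=\infty$ then
$\psi$ is not $f$-summable. In this case the set of $x$ for which
$\|p\w-x\|<\psi(|p|)$ has infinitely many solutions of each sign in every
residue class has full $\cH^f$-measure.

The second case occurs whenever $\sum q_kf(\psi(q_k))=\infty$.
\end{theorem}

For $f(r)=r$ we have $\beta_k=\sum_{q_k\le p<q_{k+1}}\min(\psi(p),\eta_k)$, and
we recover the theorem of \cite{FK}. For $\psi(p)=p^{-\mu}$ the last sentence
applies to $f(r)=r^{1/\mu}$, while the choice $M=q_k$ gives convergence for
larger exponents. This recovers \cite[Theorem 3.2]{ST}. A close variant of
$\sum\beta_k$ with $f(r)=r^s$ was introduced in \cite{KRW}, where its exponent
of convergence is shown to be the dimension. The cover in the first half of the
proof comes from that paper.

\begin{proof}
Suppose that $\sum\beta_k<\infty$. Let $M_k$ attain the minimum, and put
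$$u_k:=(M_k-q_k)\eta_k/q_k\le1,\qquad P:=\N\cap\bigcup_k[M_k,q_{k+1}).$$
Then $\sum q_kf(u_k)$ and $\sum_{p\in P}f(\psi(p))$ are finite. Since
$f(u_k)\ge f(1)u_k$, we get $(M_k-q_k)\eta_k\to0$, that is,
$M_k-q_k=o(q_{k+1})$. So for large $k$ the set $P\cap[q_{k-2},q_k)$ has at least
$q_k/4$ elements. As $\psi$ is non-increasing, it follows that
$$\sum_kq_kf(\psi(q_k))<\infty.$$
This proves the last sentence of the theorem.

Group the balls $B(p\w,\psi(p))$, $q_k\le p<M_k$, by the residue of $p$ modulo
$q_k$. The union of each group has diameter at most $u_k+2\psi(q_k)$. Use these
unions, together with the individual balls for $p\in P$. Since $f$ is
subadditive, the sum of $f(\diam)$ over all these sets is finite. Negative $p$
are treated symmetrically, and the Hausdorff--Cantelli lemma gives
$\cH^f(W_\w(\psi))=0$.

By Theorem~\ref{main} it remains to show that $\sum\beta_k<\infty$ when $\psi$
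is $f$-summable. If $Q<q_{k+1}$, the numbers $p\w-z$ with $0\le p\le Q$ and
$z\in\Z$ are $\eta_k$-separated, so $\nu(Q,r)\ll1+r/\eta_k$. Therefore, for
$k\ge2$ and $q_k\le Q<q_{k+1}$,
\begin{equation}\label{eq:low}
N(Q,r)\gg Q\min(1,\eta_k/r),\qquad
N(Q,r)\gg N(q_k-1,r)\gg\min(q_k,1/r).
\end{equation}
We call this $k$ the \emph{level} of the box $(Q,r)$. The box is \emph{thin} if
$r\le\eta_k$, and \emph{thick} otherwise.

Take a family of boxes of finite total cost covering all large integers. We may
discard the boxes with $Q<q_2$, and any finite number of others. Since
$f(r)/r\ge f(1)$, the second bound in \eqref{eq:low} lets us assume that
$q_kf(r)\ll c(Q,r)$ for every box of level $k$. By the first bound, a thin box
satisfies $Qf(r)\ll c(Q,r)$. For a thick box the first bound and the inequality
$f(u)\le(1+u/r)f(r)$ give
\begin{equation}\label{eq:thick}
q_kf(Q\eta_k/q_k)\le q_kf(r)+Q\eta_kf(r)/r\ll c(Q,r).
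\end{equation}

Let $M_k-1$ be the largest $Q$ among the thick boxes of level $k$, and put
$M_k:=q_k$ if there are none. By \eqref{eq:thick},
$$\sum_kq_kf\big((M_k-q_k)\eta_k/q_k\big)<\infty.$$
Assign each large $p\in[M_k,q_{k+1})$ to a box $(Q,r)$ which covers it, so that
$f(\psi(p))\le f(r)$. A thin box receives at most $Q$ integers. If the box is
thick, its level $j$ exceeds $k$ by the choice of $M_k$, and so $p<q_j$. Thus a
thick box of level $j$ receives at most $q_j$ integers. In both cases the sum of
$f(\psi(p))$ over the integers assigned to the box is $\ll c(Q,r)$. Hence
$\sum\beta_k<\infty$.
\end{proof}

We remark that $r^s$ cannot be replaced by a general gauge in
\eqref{eq:series}, even for rotations. Take $f(r)=1/\log_2(4/r)$ for $0<r\le1$,
and take $\w$ with $q_{k+1}\ge4^{q_k^2}$. Let $\psi(p)=2^{-q_k^2}/p$ for
$q_k\le p\le2^{q_k^2}$, and $\psi(p)=\psi(q_{k+1})$ for $2^{q_k^2}<p<q_{k+1}$.
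The choice $M=2^{q_k^2}+1$ gives $\beta_k\ll1/q_k$, so $\cH^f(W_\w(\psi))=0$.
But by \eqref{eq:low} the powers of $2$ between $q_k$ and $2^{q_k^2}$ supply
$\gg q_k^2$ terms of size $\gg1/q_k$ to the analogue of \eqref{eq:series}, which
therefore diverges.

\section{Billiard results}\label{s4}

Consider a generalized parallelogram, that is, a polygon each of whose sides is
horizontal or makes the angle $\alpha$ with the horizontal. We assume that
$\w:=2\alpha/\pi$ is irrational. In the cross section of rays of direction
$\theta$, let $F_\theta$ be the set of rays whose forward orbit never returns to
that direction. We use the following estimate from
\cite[Lemma 4.3 and the proof of Theorem 4.1]{ST}. There are a constant $C$ and
a decomposition $F_\theta=F_\theta^-\cup F_\theta^+$ such that, for every
$p\ge1$, each of $F_\theta^-$ and $F_\theta^+$ is covered by at most $Cp$
intervals. Their total lengths are at most
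$$C|\sin(\theta-2p\alpha)|\qquad\text{and}\qquad
C|\sin(\theta-\alpha+2p\alpha)|$$
respectively.

Theorem 4.6 of \cite{ST} gives the lower bound $s/(1-s)$ for the dimension of
the set of directions with $F_\theta$ of lower box dimension at most $s$. The
following is a counterpart for Hausdorff measures. It does not change the bound
$1/2$ which \cite{ST} gives for all directions.

\begin{theorem}
Let $f$ and $g$ be gauges on the line. Suppose that $p\,g(\psi(p)/p)\to0$, and
that $\sum\beta_k=\infty$ for $\w$, $\psi$ and $f$. Then
$\{\theta:\cH^g(F_\theta)=0\}$ has full $\cH^f$-measure. In particular, for
$0<s\le1/2$ the set $\{\theta:\cH^s(F_\theta)=0\}$ has full
$\cH^{s/(1-s)}$-measure.
\end{theorem}

\begin{proof}
By Theorems~\ref{rot} and~\ref{main}, the set of $x\in\T$ for which each of
$$\|x-p\w\|<\psi(p),\qquad\|x-\alpha/\pi+p\w\|<\psi(p)$$
has infinitely many solutions $p\in\N$ has full $\cH^f$-measure. Let
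$\theta/\pi$ lie in this set modulo $1$. For infinitely many $p$ the set
$F_\theta^-$ is covered by $O(p)$ intervals of total length $O(\psi(p))$, and
hence by $O(p)$ intervals of length $\psi(p)/p$. So $\cH^g(F_\theta^-)=0$, and
likewise $\cH^g(F_\theta^+)=0$.

For the last claim put $\mu:=(1-s)/s$, $f(r):=r^{1/\mu}$ and $g(r):=r^s$. Let
$\psi(p):=(kp)^{-\mu}$ for $q_k\le p<q_{k+1}$, and $\psi(p):=1$ for $p<q_1$.
Then $p\,g(\psi(p)/p)=k^{-\mu s}\to0$, while
$\sum q_kf(\psi(q_k))=\sum1/k=\infty$.
\end{proof}

\end{document}
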